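\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16.8cm,textheight=23.2cm,centering]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]

\newcommand{\ud}{\mathrm{d}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\kl}{\mathrm{Kl}}
\newcommand{\ST}{\mu_{\mathrm{ST}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bQ}{\mathbf{Q}}
\renewcommand{\bmod}[1]{\,(\mathrm{mod}\,#1)}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Horizontal cancellation of Kloosterman sums over primes and a walk on residue classes}
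\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11L05, 11L20, 11N36, 11T23, 11D45}
\keywords{Kloosterman sums, prime moduli, Sato--Tate distribution, trilinear forms}

\begin{abstract}
Let $\kl(a,q)$ be the normalized Kloosterman sum modulo $q$. Katz's horizontal Sato--Tate conjecture predicts that $\kl(a,p)$ has mean zero as $p$ runs over the primes. We prove this for almost all $a$ up to an arbitrarily small power of the modulus: for each fixed $\varepsilon>0$ and all $A\ge X^\varepsilon$,
\[
\frac1A\sum_{a\le A}\Big|\sum_{p\le X}\kl(a,p)\Big|=o(\pi(X)).
\]
With an equally short average we obtain the joint Sato--Tate law for products of three primes of the same size. Both results rest on a power-saving estimate for trilinear forms in the modulus. Its proof combines a sharp count of four-cycles of congruences with the spreading of a walk on residue classes.
\end{abstract}

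\maketitle

\section{Introduction and main results}

\subsection{Background and main results}
For integers $q\ge1$ and $a$, put
\[
\kl(a,q)=\frac1{\sqrt q}\ \sideset{}{^*}\sum_{u\bmod q}\ue\Big(\frac{au+\overline u}{q}\Big).
\]
When $q=p$ is prime, Weil's bound lets us write $\kl(a,p)=2\cos\theta_p(a)$ with $\theta_p(a)\in[0,\pi]$. Katz \cite{Ka88} proved that the angles $\theta_p(a)$, $a\in\F_p^\times$, equidistribute for the measure $\ud\ST=\frac2\pi\sin^2\theta\,\ud\theta$ as $p\to\infty$. He had earlier proposed the same law with the roles of $a$ and $p$ exchanged \cite{Ka80}.

\begin{conjecture}[Katz]\label{conj}
For every integer $a\ne0$, the angles $\theta_p(a)$ are equidistributed for $\ST$ as $p$ runs over the primes.
\end{conjecture}

The first moment of this conjecture is the assertion
\begin{equation}\label{eq:first}
\sum_{p\le X}\kl(a,p)=o(\pi(X)).
\end{equation}
Its analogues for cubic Gauss sums and for Sali\'e sums are theorems of Heath-Brown and Patterson \cite{HP79} and of Duke, Friedlander and Iwaniec \cite{DFI95}. For Kloosterman sums it is not known for any $a\neq0$, and the progress so far concerns composite moduli. Fouvry and Michel \cite{FM07} showed that $\kl(1,q)$ changes sign infinitely often on squarefree $q$ with at most $23$ prime factors. After many refinements this number is now $3$; see Matom\"aki and Xi \cite{MX26} and the references there. Xi \cite{Xi26} proved that $\sum_{q\le X}|\kl(1,q)|\asymp X(\log X)^{\frac8{3\pi}-1}$; see also Jiang and Lau \cite{JL26}. This is the order of magnitude one expects if the angles at the different prime factors of $q$ are independent and distributed according to $\ST$.

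Prime moduli become accessible after a long average over $a$. Michel's estimate for incomplete sums \cite[Corollaire 2.9]{Mi95} gives Conjecture \ref{conj} in the mean over $a\le X^{1/2+\varepsilon}$, and the large sieve gives \eqref{eq:first} for almost all $a\le X^{1+\varepsilon}$. Shparlinski \cite{Sh08} treated the two-parameter family. The exponent $1/2$ is the P\'olya--Vinogradov barrier: for a single prime $p$, no cancellation is known in $\sum_{a\le p^{1/2-\varepsilon}}\kl(a,p)$. Our main theorem shows that any positive exponent suffices for \eqref{eq:first}.

\begin{theorem}\label{thm:main}
Fix $\varepsilon>0$. As $X\to\infty$, uniformly for $A\ge X^\varepsilon$,
\[
\frac1A\sum_{1\le a\le A}\Big|\sum_{p\le X}\kl(a,p)\Big|=o(\pi(X)).
\]
In particular, \eqref{eq:first} holds for all but $o(X^\varepsilon)$ of the positive integers $a\le X^\varepsilon$.
\end{theorem}

The theorem is unconditional. It does not prove \eqref{eq:first} for any prescribed $a$, and it does not cover the higher moments in Conjecture \ref{conj}. For products of three primes we do obtain all moments, together with the independence underlying the heuristics of \cite{Xi26}. If $q=p_1\cdots p_h$ is squarefree, then $\kl(a,q)=\prod_i2\cos\theta_{p_i}(a\overline{(q/p_i)}^2)$. Let $\boldsymbol\theta(a;p_1,\dots,p_h)$ be the vector of these $h$ angles, and let $\mathcal P_h(Y)$ be the set of $h$-tuples of distinct primes in $(Y,2Y]$.

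\begin{theorem}\label{thm:joint}
Fix $\varepsilon>0$, an odd integer $h\ge3$ and a continuous function $\Phi$ on $[0,\pi]^h$. As $Y\to\infty$, uniformly for $Y^\varepsilon\le A\le Y^{1/\varepsilon}$,
\[
\frac1A\sum_{1\le a\le A}\Big|\frac1{|\mathcal P_h(Y)|}\sum_{\mathbf p\in\mathcal P_h(Y)}\Phi(\boldsymbol\theta(a;\mathbf p))-\int\Phi\,\ud\ST^{\otimes h}\Big|\longrightarrow0.
\]
\end{theorem}

Thus for almost all $a\le Y^\varepsilon$, the sum $\kl(a,p_1p_2p_3)$ takes each sign asymptotically half of the time, and its absolute value has mean $(8/(3\pi))^3+o(1)$.

The Kuznetsov formula gives cancellation in $\kl(a,q)$ over the multiples of a given integer. By the parity phenomenon, information of this kind cannot detect primes. One also needs an estimate with arbitrary coefficients on the factors of the modulus, and we prove the following one. Here $n\sim N$ means $N<n\le2N$.

\begin{theorem}\label{thm:trilinear}
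For each $\varepsilon>0$ there is $\delta>0$ with the following property. Suppose that
\begin{equation}\label{eq:ranges}
X=RBC,\qquad 1\le R\le B\le C\le X^{\frac12-\varepsilon},\qquad X^\varepsilon\le M,N\le X^{1/\varepsilon}.
\end{equation}
Let $|\alpha_r|,|\beta_b|,|\gamma_c|\le1$, with $(\alpha_r)$ supported on primes. Then
\[
\sum_{m\sim M}\sum_{n\sim N}\Big|\sum_{\substack{r\sim R,\ b\sim B,\ c\sim C\\(rbc,m)=1}}\mu^2(rbc)\alpha_r\beta_b\gamma_c\,\kl(mn,rbc)\Big|\ll_\varepsilon MNX^{1-\delta}.
\]
\end{theorem}

\subsection{Sketch of the proof}
After averaging over $a$, the spectral large sieve of Deshouillers and Iwaniec \cite{DI82} gives $\kl(a,q)$ a level of distribution slightly above $X^{1/2}$. The sum of $\mu(d)$ over $d\mid q$, $d\le\sqrt{2X}$, vanishes for every composite $q\le2X$ with a prime factor above $\sqrt{2X}$. The remaining composite moduli essentially factor as in Theorem \ref{thm:trilinear}, so everything reduces to that theorem.

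By twisted multiplicativity, $\kl(mn,rbc)$ is a product of three functions, each evaluated at a residue class that depends on all the variables. We treat the functions modulo $b$ and modulo $c$ as arbitrary. There are about $R^2,B^2,C^2$ residue classes of the three kinds, and for fixed $m$ the sum runs over about $(R^2B^2C^2)^{1/2}$ triples of them. At exactly this density, repeated use of Cauchy's inequality neither gains nor loses a power of $X$. The same threshold occurs in the refutation of random $3$-SAT formulas \cite{FGK05}. The variable $m$ puts us slightly above it.

We remove the function modulo $c$ by Cauchy's inequality, as in \cite[Proposition 7.2]{FM07}. This produces a walk on the residue classes modulo the primes $r$. Each step of the walk is labelled by two residue classes with moduli of size $B$. We show that the endpoint of the walk spreads over at least $RX^{\varepsilon/4}$ classes after a bounded number of steps, even when the starting point and one label of each step are prescribed. This is an $\ell^2$-flattening statement in the spirit of Bourgain and Gamburd \cite{BG08}. No group is available here, and the input is instead the Diophantine count of Section \ref{sec:cycles}.

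Gluing many copies of the walk along their labels then gives a weighted sum of products of $2s$ Kloosterman sums to prime moduli. The weight is spread over many more than $R^{3s}$ of the $R^{4s}$ possible arguments. Only at this point is the variable $n$ used. A high moment estimate of Burgess type \cite{Bu62}, based on Katz's independence theorem, shows that the sum over $n$ cancels outside about $R^{3s}$ arguments.

\subsection*{Notation}
The letters $p$ and $r$, with or without decorations, denote primes. We write $F\lessapprox G$ if $F\ll_\eta X^\eta G$ for every $\eta>0$, and we use the divisor bound freely. For a matrix $\bA$, we denote the operator norm by $\|\bA\|$ and the Schatten norms by $\|\bA\|_2$ and $\|\bA\|_4$. Thus $\|\bA\|_4^4=\|\bA\bA^*\|_2^2$. For matrices with non-negative entries this is increasing in each entry.

\section{Four-cycles of congruences}\label{sec:cycles}

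In this section all size parameters lie in $[1/2,X]$. For a prime $p\sim P$, an integer $q\sim Q$ and classes $\xi\bmod p$, $\zeta\bmod q$, we consider the triples $d\sim D$, $u\sim U$, $v\sim V$ such that
\begin{equation}\label{eq:path}
(d,pq)=1,\qquad du\equiv\xi\bmod p,\qquad dv\equiv\zeta\bmod q,\qquad pu\equiv qv\bmod d.
\end{equation}
Such a triple is a path of length two from $(p,\xi)$ to $(q,\zeta)$, so a pair of them is a four-cycle.

\begin{lemma}\label{lm:cycles}
Suppose that $PU=QV$, $Q\le D$ and $PV\le DQ$. Let $\varrho_1(p,\xi;q,\zeta)$ count the solutions of \eqref{eq:path} with $p\nmid qv$. Then
\[
\sum_{p,\xi,q,\zeta}\varrho_1(p,\xi;q,\zeta)^2\lessapprox U^2(P^2+V^2).
\]
\end{lemma}

\begin{proof}
Let $(d,u,v)$ and $(d',u',v')$ be two solutions with the same $p,\xi,q,\zeta$. Define integers $e,e',f$ by
\begin{equation}\label{eq:eef}
pu-qv=de,\qquad pu'-qv'=d'e',\qquad dv-d'v'=qf.
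\end{equation}
Then $p\nmid ee'$ and $|e|,|e'|\le4QV/D\le4V$. Put $\Delta=uve'-u'v'e$. From \eqref{eq:eef} we get
\[
q\Delta\equiv-ee'(du-d'u')\equiv0\bmod p
\]
and
\[
p\Delta=(qv+de)ve'-(qv'+d'e')v'e=q(e'v^2-ev'^2+ee'f).
\]
Hence $\Delta=\lambda pq$ for an integer $\lambda$, and
\begin{equation}\label{eq:lambda}
\lambda p^2+ev'^2=e'(v^2+ef),\qquad |\lambda|\le\Lambda:=\frac{32UV^2}{PD}.
\end{equation}

Suppose first that $\lambda=0$. Fix $p,q,d,u,v$ and let $g=(uv,e)$. Then $u'v'=juv/g$ and $e'=je/g$ for an integer $1\le j\le4g$. This leaves $\lessapprox g$ choices for $(u',v',e')$, and these determine $d'$. Write $w=pu$ and $w'=pu-qv\ne0$. Then $g\mid(w^2,w')$, and the pair $(w,w')$ leaves $\lessapprox1$ choices for $(p,q,d,u,v)$. So this case contributes
\[
\lessapprox\sum_{w\le4PU}\ \sum_{0<|w'|\le4PU}(w^2,w')\lessapprox P^2U^2.
\]

Now suppose that $\lambda\ne0$, and fix $\lambda,p,v'$. The left side of the equation in \eqref{eq:lambda} is not divisible by $p$, so it is not zero. For each $e$ there are therefore $\lessapprox1$ choices for $e'$. Given $e$ and $e'$, the equation fixes $v^2$ modulo $e$. If $s(e)^2$ is the largest square dividing $e$, this leaves $\lessapprox s(e)V/|e|$ choices for $v$. Since $\sum_{0<|e|\le4V}s(e)/|e|\lessapprox1$, there are $\lessapprox V$ choices for $(e,e',v)$. They determine $f$.

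With these values fixed, $(d,q)$ is a vector with coprime coordinates in the lattice
\[
dv\equiv qf\bmod{v'},\qquad de+qv\equiv0\bmod p.
\]
This lattice has index $pv'/g$ in $\Z^2$, where now $g=(v,v',f)$. By \eqref{eq:lambda} we have $g\mid\lambda p^2$, so $g\mid(\lambda,v')$. Order the possible vectors $(d,q)$ by slope. Consecutive ones form with the origin non-overlapping triangles of area at least $pv'/(2g)$, inside a rectangle of area $4DQ$ (compare \cite{HB84}). The number of vectors is thus
\[
\ll1+\frac{gDQ}{PV}\ll(\lambda,v')\frac{DQ}{PV}.
\]
Finally, \eqref{eq:eef} determines $d',u,u'$. This case contributes
\[
\lessapprox PV\cdot\frac{DQ}{PV}\sum_{v'\sim V}\ \sum_{0<|\lambda|\le\Lambda}(\lambda,v')\lessapprox DQV\Lambda\ll U^2V^2,
\]
where we used $PU=QV$.
\end{proof}

\begin{lemma}\label{lm:twoprimes}
Suppose that $Q=P\le D$ and $V=U\le D$. For distinct primes $p,q\sim P$, let $\varrho_2(p,\xi;q,\zeta)$ count the solutions of \eqref{eq:path} with $p\nmid u$ and $q\nmid v$. Then
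\[
\sum_{p\ne q}\sum_{\xi,\zeta}\varrho_2(p,\xi;q,\zeta)^2\lessapprox U^2\Big(P^2+U^2+D+\frac{D^2}{P^2}\Big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lm:cycles} it is enough to treat the solutions with $v=pv_0$. For these $u=qv_0+de_0$ with $|e_0|\le4$. Their total number, over all $p,\xi,q,\zeta$, is $\ll PDU$.

Now fix $p,\xi,q,\zeta$. There are $\ll U/P$ choices for $(v_0,e_0)$. For each of them, $dv\equiv\zeta\bmod q$ puts $d$ in one class modulo $q$. The congruence $d(qv_0+de_0)\equiv\xi\not\equiv0\bmod p$ puts $d$ in at most two classes modulo $p$. So there are $\ll(U/P)(1+D/P^2)$ solutions. The product of the two bounds is $DU^2(1+D/P^2)$.
\end{proof}

In the next lemma the variable corresponding to $u$ is allowed to be the largest one.

\begin{lemma}\label{lm:schatten}
Let $1\le R\le B\le C$. Let $\bB$ be the matrix with rows $(r,\xi\bmod r)$, $r\sim R$, and columns $(b,\zeta\bmod b)$, $b\sim B$, whose entries are
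\[
\mathbf 1_{r\nmid b}\cdot\#\{c\sim C:\ bc\equiv\xi\bmod r,\ rc\equiv\zeta\bmod b\}.
\]
Then $\|\bB\|_4\lessapprox C$.
\end{lemma}

\begin{proof}
Expand $\|\bB\|_4^4$. For fixed moduli $r,r',b,b'$ we count the points in $(C,2C]^4$ of a sublattice of $\Z^4$. Cover this cube by $O((C/B)^4)$ cubes of side $B$, and take differences of the lattice points in each. This gives $\|\bB\|_4\ll(C/B)\|\bB_0\|_4$, where $\bB_0$ is defined like $\bB$ with $|c|\le B$ in place of $c\sim C$. We split $\bB_0$ into $\lessapprox1$ parts and show that each has $\|\cdot\|_4^4\lessapprox B^4$.

The part with $r\mid c$ has entries at most $2$, and their sum is $\ll B^2$. Here we use $\|\cdot\|_4\le\|\cdot\|_2$.

The other parts have $r\nmid c$ and $\pm c\sim U$ with $1/2\le U\le B/2$. The sign only permutes rows and columns, so we take it positive. Call such a part $\bB_U$. The entries of $\bB_U\bB_U^*$ with distinct primes are the numbers $\varrho_2$ with $P=R$ and $D=B$. By Lemma \ref{lm:twoprimes} their squares sum to $\lessapprox B^4$. If the two primes are equal, the two values of $c$ are congruent modulo $b$ and hence equal. This leaves the $O(R^2)$ diagonal entries, each of which is $\lessapprox B^2/R$.
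\end{proof}

\section{Basics on Kloosterman sums}

We shall use the bound $|\kl(a,q)|\le\tau(q)$ and the identity
\begin{equation}\label{eq:twisted}
\kl(a,q_1q_2)=\kl(a\overline{q_2}^2,q_1)\kl(a\overline{q_1}^2,q_2),\qquad(q_1,q_2)=1.
\end{equation}
The function $\sym_k\theta=\sin((k+1)\theta)/\sin\theta$ is a polynomial of degree $k$ in $2\cos\theta$. For $k\ge1$ it has mean zero with respect to $\ST$.

The following consequence of the work of Deligne and Katz is \cite[Proposition 3.2]{FGKM14}, extended by linearity from monomials to polynomials. See also \cite{FKM15}.

\begin{lemma}\label{lm:katz}
Let $\Phi_1,\dots,\Phi_h$ be fixed polynomials. For any prime $p$ and distinct $n_1,\dots,n_h\in\F_p^\times$,
\[
\sum_{u\in\F_p^\times}\prod_{i\le h}\Phi_i(\kl(n_iu,p))=p\prod_{i\le h}\int\Phi_i(2\cos\theta)\,\ud\ST+O(p^{1/2}).
\]
\end{lemma}

Put $\cV=\{(r,u):r\sim R,\ u\in\F_r^\times\}$, so that $|\cV|\ll R^2$.

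\begin{lemma}\label{lm:moment}
Fix $\varepsilon>0$ and positive integers $k,s,j$. Suppose that $R\ge X^\varepsilon$, $N\le X^{1/\varepsilon}$ and $N^j\ge R^s$. For any numbers $|\xi_n(r_1,\dots,r_{2s})|\le1$,
\[
\sum_{(r_1,u_1),\dots,(r_{2s},u_{2s})\in\cV}\Big|\frac1N\sum_{n\sim N}\xi_n(r_1,\dots,r_{2s})\prod_{i\le2s}\sym_k\theta_{r_i}(nu_i)\Big|^{2j}\ll R^{3s}.
\]
\end{lemma}

\begin{proof}
After expanding the power, the left side is at most
\[
N^{-2j}\sum_{n_1,\dots,n_{2j}\sim N}\Big(\sum_{r\sim R}\Big|\sum_{u\in\F_r^\times}\prod_{l\le2j}\sym_k\theta_r(n_lu)\Big|\Big)^{2s}.
\]
There are $O(N^j)$ tuples in which no value occurs exactly once. They contribute $O(N^{-j}R^{4s})$. For any other tuple, only $O(1)$ primes $r\sim R$ divide some $n_l$ or some non-zero difference $n_l-n_{l'}$. For the remaining primes the sum over $u$ is $O(R^{1/2})$, by Lemma \ref{lm:katz}. The sum over $r$ is therefore $O(R^{3/2})$.
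\end{proof}

We also need an estimate over moduli in arithmetic progressions.

\begin{lemma}\label{lm:typeI}
Let $w$ be a fixed smooth function supported in $[1,2]$. Suppose that $1\le A\le X^{3/2}$ and $X^{1/2}\le Q\le X$. For $|\xi_a|,|\lambda_q|\le1$,
\[
\sum_{1\le a\le A}\xi_a\sum_{q\le Q}\lambda_q\sum_{c\equiv0\bmod q}w\Big(\frac cX\Big)\kl(a,c)\lessapprox(AQX)^{1/2}\big(Q+A+(AX)^{1/2}\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We quote four results from \cite{DI82}. The Kuznetsov formula for $\Gamma_0(q)$ \cite[Theorem 1]{DI82} has the shape
\[
\sum_{c\equiv0\bmod q}\frac{\kl(a,c)}{\sqrt c}\,\phi\Big(\frac{4\pi\sqrt a}{c}\Big)=\int_{(q)}\widehat\phi(f)\,\overline{\rho_f(a)}\rho_f(1)\,\ud f.
\]
The integral runs over the holomorphic, Maass and Eisenstein spectra, and $\rho_f$ denotes the Fourier coefficients at $\infty$ with the usual normalizing factors included. Let $t_f$ be the spectral parameter or the weight. The exceptional forms have $t_f=i\vartheta_f$ with $0<\vartheta_f\le1/4$.

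Suppose that $\phi$ is supported in $[Y,8Y]$ with $Y\le1$, and that $\phi^{(i)}\ll Y^{-i}$ for $i\le4$. By \cite[Lemma 7.1]{DI82}, the ratio $\widehat\phi(f)/(1+|\log Y|)$ is $\ll Y^{-2\vartheta_f}$ for exceptional $f$ and $\ll(1+|t_f|)^{-5/2}$ otherwise. For $T,Z\ge1$, $A\ge1/2$ and $\eta>0$, Theorems 2 and 6 of \cite{DI82} give
\begin{align}
\int_{(q),\,|t_f|\le T}\Big|\sum_{a\sim A}\xi_a\overline{\rho_f(a)}\Big|^2\ud f&\ll_\eta\Big(T^2+\frac{A^{1+\eta}}q\Big)A,\label{eq:DI2}\\
\sum_{q\le Q}\ \sum_{f\text{ exceptional}}Z^{4\vartheta_f}\Big|\sum_{a\sim A}\xi_a\overline{\rho_f(a)}\Big|^2&\ll_\eta(QA)^\eta(Q+A+AZ)A.\label{eq:DI6}
\end{align}

It suffices to prove the lemma with $a\sim A$ and $1/2\le A\le X^{3/2}$. Put $Y=\pi\sqrt A/X$. Fix a smooth $\phi_0$ supported in $[1,8]$ and equal to $1$ on $[2,6]$. We may insert the factor $\phi_0(4\pi\sqrt a/(cY))$, and then apply Mellin inversion to $\sqrt t\,w(t)$. This writes our sum as $X^{1/2}$ times an integral over $\tau\in\mathbb R$, against a rapidly decreasing function, of the sums
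\[
\sum_{q\le Q}\lambda_q\int_{(q)}\widehat\phi_\tau(f)\,\rho_f(1)\sum_{a\sim A}\xi_aa^{-i\tau/2}\,\overline{\rho_f(a)}\,\ud f,\qquad\phi_\tau(y)=\phi_0(y/Y)y^{i\tau}.
\]
The bounds for $\widehat\phi_\tau$ depend polynomially on $\tau$, so this dependence is harmless.

By Cauchy's inequality and \eqref{eq:DI2} in dyadic ranges of $t_f$, the non-exceptional spectrum contributes
\[
\lessapprox A^{1/2}\sum_{q\le Q}(1+A/q)^{1/2}\ll(AQ)^{1/2}(Q+A)^{1/2}.
\]
For the exceptional spectrum, note that $Y^{-1}\le Z_1Z_2$ with $Z_1=X^{1/2}$ and $Z_2=1+(X/A)^{1/2}$. We apply Cauchy's inequality and then \eqref{eq:DI6}, with $Z_1$ for $\rho_f(1)$ and with $Z_2$ for the sum over $a$. The result is $\lessapprox(AQ)^{1/2}(Q+A+(AX)^{1/2})^{1/2}$.
\end{proof}

\section{A walk on residue classes}\label{sec:walk}

No Kloosterman sums occur in this section. We assume \eqref{eq:ranges}, which implies
\begin{equation}\label{eq:room}
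R\ge RB/C=X/C^2\ge X^{2\varepsilon}.
\end{equation}
Implied constants may depend on $\varepsilon$. Put
\[
\nu=\lceil1/\varepsilon\rceil,\qquad\sigma=\frac{\varepsilon}{8\nu+8},\qquad\cW=\{(b,v):b\sim B,\ v\in(\Z/b\Z)^\times\}.
\]

A \emph{cell} is a tuple $\kappa=(m,r,b,c)$ with $m\sim M$, $r\sim R$, $b\sim B$, $c\sim C$, where $r$ is prime and $rbc$ is squarefree and coprime to $m$. It determines two residue classes
\[
x(\kappa)=(r,m\overline{bc}^2)\in\cV,\qquad y(\kappa)=(b,m\overline{rc}^2)\in\cW.
\]
A \emph{link} is an ordered pair of cells $\kappa=(m,r,b,c)$, $\kappa'=(m,r',b',c)$ with $rb\equiv r'b'\bmod c$. Let $L(x,x')$ be the number of links with $x(\kappa)=x$ and $x(\kappa')=x'$.

There are $O(MX)$ cells. By the divisor bound, each cell lies in $\lessapprox RB/C$ links, and each $x\in\cV$ comes from $\lessapprox MBC/R$ cells. So there are $\lessapprox MR^2B^2$ links. We first discard a small proportion of them.

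\begin{lemma}\label{lm:good}
Let $1\le K\le X^\sigma$. There is a symmetric function $L^\sharp\ge0$ on $\cV^2$ with
\begin{equation}\label{eq:sharp}
L(x,x')\le L^\sharp(x,x')+O(X^{\varepsilon/2}MB^2/R^2),
\end{equation}
and a set of \emph{good} links, stable under $(\kappa,\kappa')\mapsto(\kappa',\kappa)$, with the following properties.
\begin{enumerate}
\item[(i)] All but $\lessapprox MR^2B^2/K$ links are good.
\item[(ii)] At most $K$ good links have any given values of $m$, $x(\kappa)$ and $y(\kappa')$.
\item[(iii)] If $\kappa$ lies in a good link, then at most $K(1+MC/(RB))$ cells $\tilde\kappa$ satisfy both $x(\tilde\kappa)=x(\kappa)$ and $y(\tilde\kappa)=y(\kappa)$.
\item[(iv)] If $\kappa$ lies in a good link, then
\[
\sum_{\tilde\kappa:\ y(\tilde\kappa)=y(\kappa)}L^\sharp(x(\kappa),x(\tilde\kappa))\le X^{-\sigma}M^2BC/R.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Whenever we discard a link we also discard its reverse. We can afford to discard all the links containing any one of $\lessapprox MX/K$ cells.

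\emph{Step 1: property {\rm(ii)}.} If $r\mid r'b'$, then $r'b'/r$ is at most $4B$ and is congruent to $b$ modulo $c$. There are thus $\lessapprox MX\le MR^2B^2X^{-2\varepsilon}$ such links, and we discard them. Any other link gives a solution
\[
(p,q,d,u,v)=(r,b',c,b,r')
\]
of \eqref{eq:path} with $p\nmid qv$, and it has $x(\kappa)=(r,m\overline\xi^2)$ and $y(\kappa')=(b',m\overline\zeta^2)$. For fixed $m$, these two classes leave $\lessapprox1$ choices for $(\xi,\zeta)$. Apply Lemma \ref{lm:cycles} with $(P,Q,D,U,V)=(R,B,C,B,R)$. It shows that $\lessapprox MR^2B^2$ pairs of the remaining links share the values of $m,x(\kappa),y(\kappa')$. So $\lessapprox MR^2B^2/K$ links lie in classes with more than $K$ members, and we discard them.

\emph{Step 2: property {\rm(iii)}.} Let $\bA(x,y)$ count the cells with $x(\kappa)=x$ and $y(\kappa)=y$. Two such cells have the same $r,b$ and satisfy $rb\mid m\tilde c^2-\tilde mc^2$. Separating the case where this difference is zero, we obtain
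\begin{equation}\label{eq:A2}
\|\bA\|_2^2\lessapprox MX+M^2C^2=MX\Big(1+\frac{MC}{RB}\Big).
\end{equation}
Hence $\lessapprox MX/K$ cells violate the bound in (iii), and we discard their links.

We record one more bound for $\bA$. Write $\bA=\sum_m\bA_m$ according to the value of $m$. Entrywise we have $\bA_m\le\Pi_1\bB\Pi_2^*$, where $\bB$ is as in Lemma \ref{lm:schatten}. Here $\Pi_1,\Pi_2$ are the incidence matrices of the map $\xi\mapsto m\overline\xi^2$ on units, for moduli coprime to $m$. This map is $\lessapprox1$ to one, so $\|\Pi_1\|,\|\Pi_2\|\lessapprox1$. Therefore
\begin{equation}\label{eq:A4}
\|\bA\|_4\lessapprox MC.
\end{equation}

\emph{Step 3: construction of $L^\sharp$.} Let $x=(r,u)$ and $x'=(r',u')$. If $r=r'$ we set $L^\sharp(x,x')=L(x,x')$. A link with $r=r'$ has $b\equiv b'\bmod c$, and hence $b=b'$. So this value is zero unless $x=x'$, and
\begin{equation}\label{eq:diag}
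L^\sharp(x,x)\lessapprox MBC/R.
\end{equation}

If $r\ne r'$, let $L_0(x,x')$ count the $b,b'\sim B$ and $c\sim C$ with
\[
(bc)^2u\equiv1\bmod r,\qquad(b'c)^2u'\equiv1\bmod{r'},\qquad rb\equiv r'b'\bmod c.
\]
Lemma \ref{lm:twoprimes} with $(P,D,U)=(R,C,B)$, together with $C\le RB$, gives $\sum L_0^2\lessapprox B^4$. For fixed $r\ne r'$ we also have $\sum_{u,u'}L_0\lessapprox B^2$. Indeed, the divisor bound applies to $c$ when $rb\ne r'b'$, and there are $\ll BC/R\le B^2$ solutions with $rb=r'b'$.

Let $F$ equal $L_0$ where $L_0>X^{\varepsilon/2}B^2/R^2$, and zero elsewhere. Regard its restriction to fixed $r\ne r'$ as a function $F_{r,r'}$ on $(\Z/rr'\Z)^\times$. Then $\sum F\lessapprox X^{-\varepsilon/2}R^2B^2$, and so
\begin{equation}\label{eq:F}
\sum_{r\ne r'}\|F_{r,r'}\|_{\ell^2}^2\lessapprox B^4,\qquad\sum_{r\ne r'}\|F_{r,r'}\|_{\ell^1}^2\lessapprox X^{-\varepsilon/2}R^2B^4.
\end{equation}
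For $r\ne r'$ define
\[
L^\sharp(x,x')=\sum_{\substack{m\sim M\\(m,rr')=1}}F\big((r,\overline mu),(r',\overline mu')\big).
\]
The same sum with $L_0$ in place of $F$ is at least $L(x,x')$. This proves \eqref{eq:sharp}.

The average over $m$ reduces the $\ell^2$-norm. Since $rr'\ll M^\nu$, orthogonality of characters gives
\[
\sum_{\chi\bmod{rr'}}\Big|\sum_{m\sim M}\chi(m)\Big|^{2\nu}\lessapprox M^{2\nu}.
\]
So the inner sum exceeds $MX^{-2\sigma}$ in absolute value for $\lessapprox X^{4\nu\sigma}$ characters. For these we bound the Fourier coefficient of $F_{r,r'}$ by its $\ell^1$-norm. Parseval's identity and \eqref{eq:F} then yield
\begin{equation}\label{eq:mix}
\sum_{r\ne r'}\sum_{u,u'}L^\sharp(x,x')^2\lessapprox M^2B^4\big(X^{-4\sigma}+X^{4\nu\sigma-\varepsilon/2}\big)\ll X^{-4\sigma}M^2B^4.
\end{equation}

\emph{Step 4: property {\rm(iv)}.} The left side of (iv), summed over all cells $\kappa$, equals $\sum_{x,x'}L^\sharp(x,x')(\bA\bA^*)(x,x')$. For the terms with $r\ne r'$ we use Cauchy's inequality, \eqref{eq:mix} and \eqref{eq:A4}. For the terms with $x=x'$ we use \eqref{eq:diag} and \eqref{eq:A2}. The total is
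\[
\lessapprox M^3B^2C^2\Big(X^{-2\sigma}+\frac1M+\frac C{RB}\Big)\ll X^{-2\sigma}M^3B^2C^2.
\]
Hence $\lessapprox MX^{1-\sigma}\le MX/K$ cells violate the bound in (iv). We discard their links.
\end{proof}

A \emph{chain} of length $j$ is a sequence of good links $(\kappa_1,\kappa_1'),\dots,(\kappa_j,\kappa_j')$ with $x(\kappa_i')=x(\kappa_{i+1})$ for $i<j$. Its \emph{input}, \emph{endpoint} and \emph{output} are
\[
I=(x(\kappa_1),y(\kappa_1'),\dots,y(\kappa_j')),\qquad x=x(\kappa_j'),\qquad J=(y(\kappa_1),\dots,y(\kappa_j)).
\]
Let $t=t(\varepsilon)$ be the least even integer with $(t-1)\sigma\ge1+1/\varepsilon$. Denote by $\omega(I,x,J)$ the number of chains of length $t$ with given input, endpoint and output.

\begin{proposition}\label{prop:walk}
We have
\begin{equation}\label{eq:rows}
\max_I\sum_{x,J}\omega(I,x,J)\ll(KM)^t,\qquad\max_{x,J}\sum_I\omega(I,x,J)\ll(KM)^t,
\end{equation}
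and
\begin{equation}\label{eq:spread}
\sum_{I,x}\Big(\sum_J\omega(I,x,J)\Big)^2\lessapprox K^{2t+1}X^{-\varepsilon/2}R(MB)^{2t}.
\end{equation}
\end{proposition}

\begin{proof}
Build a chain from left to right. By (ii), there are $\ll(KM)^j$ chains of length $j$ with a given input. Building from right to left and applying (ii) to the reversed links gives the second bound in \eqref{eq:rows}.

Let $\omega_j(I,\kappa)$ count the chains of length $j$ with input $I$ and last cell $\kappa_j'=\kappa$. Put
\[
Z_j=\sum_{I,\kappa}\omega_j(I,\kappa)^2.
\]
There are $O(R^2B^{2j})$ inputs of length $j$, so $Z_1\ll(KMRB)^2$.

Consider two chains of length $j+1$ with the same input and the same last cell $\kappa^*$. Let $(\kappa^{(1)},\kappa^*)$ and $(\kappa^{(2)},\kappa^*)$ be their last links. Deleting these leaves two chains of length $j$ with the same input. The pair $(\kappa^{(1)},\kappa^{(2)})$ is itself a link, not necessarily good, and it joins the endpoints of the shorter chains. Given this link, there are $\lessapprox RB/C$ choices for $\kappa^*$. Therefore
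\[
Z_{j+1}\lessapprox\frac{RB}C\sum_I\sum_{\kappa,\tilde\kappa}\omega_j(I,\kappa)\,\omega_j(I,\tilde\kappa)\,L(x(\kappa),x(\tilde\kappa)).
\]
In every non-zero term, $\kappa$ and $\tilde\kappa$ lie in good links, and $y(\kappa)=y(\tilde\kappa)$ is the last entry of $I$.

We insert \eqref{eq:sharp}. In the part with $L^\sharp$ we bound the product of the two $\omega_j$ by the mean of their squares, and apply (iv). In the other part we use $\sum_\kappa\omega_j(I,\kappa)\ll(KM)^j$. This gives
\[
Z_{j+1}\lessapprox\frac{RB}C\Big(X^{-\sigma}\frac{M^2BC}R\,Z_j+X^{\varepsilon/2}MB^{2j+2}(KM)^{2j}\Big).
\]
Writing $Z_j=(MB)^{2j}z_j$, we have shown that
\[
z_1\ll K^2R^2,\qquad z_{j+1}\lessapprox X^{-\sigma}z_j+K^{2j}X^{\varepsilon/2}\frac{RB}{MC}.
\]
The choice of $t$ ensures that $X^{-(t-1)\sigma}R^2\le RB/(MC)$. Hence $z_t\lessapprox K^{2t}X^{\varepsilon/2}RB/(MC)$.

Finally, $I$ and $x$ determine both residue classes of the last cell. By (iii) and Cauchy's inequality, the left side of \eqref{eq:spread} is at most
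\[
K\Big(1+\frac{MC}{RB}\Big)Z_t\lessapprox K^{2t+1}X^{\varepsilon/2}\Big(\frac{RB}{MC}+1\Big)(MB)^{2t}.
\]
The last bracket is $\ll RX^{-\varepsilon}$, by \eqref{eq:ranges} and \eqref{eq:room}.
\end{proof}

\section{Trilinear forms}

We prove Theorem \ref{thm:trilinear} in a more general form, where only the factor modulo $r$ comes from a Kloosterman sum.

\begin{proposition}\label{prop:trilinear}
For each $\varepsilon>0$ there is $\delta>0$ such that the following holds under \eqref{eq:ranges}, for every fixed $k\ge1$. Let $\alpha_n(r)$, $g_n(y)$ and $h_{m,n}(c,z)$ be complex numbers of absolute value at most $1$, where $y\in\cW$ and $z$ is a class modulo $c$. For $x=(r,u)\in\cV$ put $f_n(x)=\alpha_n(r)\,\sym_k\theta_r(nu)$, and let
\[
T_n=\sum_{\kappa=(m,r,b,c)}f_n(x(\kappa))\,g_n(y(\kappa))\,h_{m,n}(c,rb),
\]
the sum being over all cells. Then $\sum_{n\sim N}|T_n|\ll_{\varepsilon,k}MNX^{1-\delta}$.
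\end{proposition}

\begin{proof}
With $t$ as above, put
\[
s=\lceil4(t+2)/\varepsilon\rceil,\qquad j=\lceil s/\varepsilon\rceil,\qquad\Omega=R^2B^{2t}\le X^{t+1}.
\]
Let $0<\delta\le\sigma/3$ be chosen at the end, and take $K=X^{3\delta}$. In this proof $F\lesssim G$ means $F\ll X^{O(\delta)}G$, where the constant in the exponent depends only on $\varepsilon$.

Suppose that $X$ is large and that $\sum_n|T_n|>MNX^{1-\delta}$. Since $T_n\ll MX$, there are $\gg NX^{-\delta}$ values of $n$ with $|T_n|\gg MX^{1-\delta}$. We call these values \emph{large}.

\emph{Step 1: passing to chains.} Let $n$ be large. Cauchy's inequality over the $O(MC^2)$ triples $(m,c,z)$ gives
\[
\sum_{\text{links}}f_n(x(\kappa))\,g_n(y(\kappa))\,\overline{f_n(x(\kappa'))\,g_n(y(\kappa'))}\gg MR^2B^2X^{-2\delta}.
\]
By Lemma \ref{lm:good}(i), the same holds for the sum over good links. Regard $f_n$ as a row vector. That sum is then $f_nH_nf_n^*$, where $H_n(x,x')$ is the sum of $g_n(y(\kappa))\overline{g_n(y(\kappa'))}$ over the good links from $x$ to $x'$. The matrix $H_n$ is Hermitian, $t$ is even, and $\|f_n\|^2\ll R^2$. The spectral theorem and Jensen's inequality give
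\[
f_nH_n^tf_n^*\ge\|f_n\|^{2-2t}(f_nH_nf_n^*)^t\gtrsim\Omega M^t.
\]
Expanding the left side, we find
\begin{equation}\label{eq:chainsum}
\Big|\sum_{I,x,J}\omega(I,x,J)\,F_n(I)\,\overline{f_n(x)}\,G_n(J)\Big|\gtrsim\Omega M^t,
\end{equation}
where $F_n(x_0,y_1,\dots,y_t)=f_n(x_0)\prod_i\overline{g_n(y_i)}$ and $G_n(y_1,\dots,y_t)=\prod_ig_n(y_i)$. From now on we use only that $F_n$ and $G_n$ are bounded. In particular $\|F_n\|^2\ll\Omega$ and $\|G_n\|^2\ll B^{2t}$.

\emph{Step 2: truncation.} Replace $\omega(I,x,J)$ by zero whenever
\[
\sum_{J'}\omega(I,x,J')>X^{-\varepsilon/4}M^t/R.
\]
By \eqref{eq:spread}, this removes a total weight $\lesssim X^{-\varepsilon/4}\Omega M^t$. So \eqref{eq:chainsum} remains true if $\delta$ is small enough in terms of $\varepsilon$.

For $x\in\cV$, let $\bQ_x$ be the matrix with $(I,J)$ entry $\omega(I,x,J)/(RM^t)$. Its entries are non-negative and do not depend on $n$. The squared operator norm of such a matrix is at most its largest row sum times its largest column sum. The truncation and \eqref{eq:rows} therefore give
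\begin{equation}\label{eq:Q}
\|\bQ_x\|^2\lesssim X^{-\varepsilon/4}R^{-3},\qquad\Big\|\sum_x\bQ_x\Big\|^2\lesssim1.
\end{equation}

\emph{Step 3: gluing $2s$ chains.} Put $\mathbf P_n=\sum_x\overline{f_n(x)}\,\bQ_x$. For large $n$, \eqref{eq:chainsum} and Cauchy's inequality give $\|F_n\mathbf P_n\|^2\gtrsim\Omega$. Using Jensen's inequality again,
\[
F_n(\mathbf P_n\mathbf P_n^*)^sF_n^*\gtrsim\Omega.
\]
The left side is non-negative for every $n$, so we may average over all $n\sim N$. We obtain
\begin{equation}\label{eq:glued}
\Omega\lesssim\sum_{I,I'}\ \sum_{\mathbf x\in\cV^{2s}}W(I,I',\mathbf x)\,|\Psi(I,I',\mathbf x)|,
\end{equation}
where
\begin{align*}
W(I,I',\mathbf x)&=(\bQ_{x_1}\bQ_{x_2}^*\cdots\bQ_{x_{2s-1}}\bQ_{x_{2s}}^*)(I,I')\ge0,\\
\Psi(I,I',\mathbf x)&=\frac1N\sum_{n\sim N}F_n(I)\overline{F_n(I')}\prod_{i\le s}\overline{f_n(x_{2i-1})}f_n(x_{2i}).
\end{align*}

There are $O(\Omega)$ inputs. So \eqref{eq:Q} gives
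\[
\sum W\lesssim\Omega,\qquad\max W\lesssim X^{-s\varepsilon/4}R^{-3s}.
\]
As $N^j\ge X^s\ge R^s$, we can apply Lemma \ref{lm:moment} for each pair $I,I'$. It gives $\sum|\Psi|^{2j}\ll\Omega^2R^{3s}$. Now H\"older's inequality in \eqref{eq:glued} yields
\[
\Omega^{2j}\lesssim\Big(\sum W\Big)^{2j-1}(\max W)\sum|\Psi|^{2j}\lesssim\Omega^{2j+1}X^{-s\varepsilon/4}\le\Omega^{2j}X^{-1}.
\]
Thus $X\ll X^{O(\delta)}$. This is false for large $X$ once $\delta$ is small enough in terms of $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trilinear}]
By \eqref{eq:twisted},
\[
\kl(mn,rbc)=\kl(n\cdot m\overline{bc}^2,r)\,\kl(n\cdot m\overline{rc}^2,b)\,\kl(mn\overline{rb}^2,c).
\]
The last two factors are $\lessapprox1$. After normalizing them we apply Proposition \ref{prop:trilinear} with $k=1$, and halve $\delta$. The absolute values in the theorem are removed by unimodular factors depending on $(m,n)$, which we include in $h_{m,n}$.
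\end{proof}

\section{Primes and products of primes}

We first pass from an average over products $mn$ to an average over all $a$.

\begin{lemma}\label{lm:factor}
Fix $\varepsilon>0$, and let $X^\varepsilon\le A\le X^{1/\varepsilon}$ and $T(a)\ll T_0$. Suppose that for each fixed $\eta>0$,
\[
\sum_{m\sim M}\sum_{n\sim N}|T(mn)|\ll_\eta\frac{MNT_0}{(\log X)^2}\qquad\text{whenever }M,N\ge X^\eta,\ MN\le A.
\]
Then $\sum_{a\le A}|T(a)|=o(AT_0)$.
\end{lemma}

\begin{proof}
Let $\eta<\varepsilon/3$. By an upper bound sieve, all but $O(\eta A/\varepsilon)$ integers $a\le A$ exceed $A^{2/3}$ and have a prime factor in $(X^\eta,A^{1/3}]$. Each of these is a product of two integers greater than $X^\eta$. By a dyadic decomposition they contribute $O_\eta(AT_0/\log X)$. Let $X\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:joint}]
By the Stone--Weierstrass theorem we may take $\Phi=\prod_i\sym_{k_i}\theta_i$ with some $k_i\ge1$. By symmetry we may assume $k_1\ge1$. Let $T(a)$ be the sum of $\Phi(\boldsymbol\theta(a;\mathbf p))$ over $\mathcal P_h(Y)$, and put $X=Y^h$.

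Take $r=p_1$, and divide the other primes into two groups of $(h-1)/2$, with products $b$ and $c$. These lie in $O(1)$ dyadic intervals of size $\asymp X^{1/2-1/(2h)}$, all above $Y$. In $T(mn)$, the terms with $(rbc,m)>1$ contribute $O(X/Y)$. The other terms have the form required in Proposition \ref{prop:trilinear}, after exchanging $b$ and $c$ if necessary. So the hypothesis of Lemma \ref{lm:factor} holds with $T_0=|\mathcal P_h(Y)|$, and in fact with a power saving.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Opening the Kloosterman sums and applying the additive large sieve gives
\[
\sum_{a\le A}\Big|\sum_{p\le X}\kl(a,p)\Big|^2\ll(A+X^2)\pi(X).
\]
This settles the range $A>X^{4/3}$. For smaller $A$, Weil's bound and the prime number theorem let us replace the condition $p\le X$ by a bounded number of smooth weights, with an arbitrarily small relative error. It is therefore enough to show that
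\begin{equation}\label{eq:goal}
\sum_{a\le A}\Big|\sum_pw\Big(\frac pX\Big)\kl(a,p)\Big|=o\Big(\frac{AX}{\log X}\Big),\qquad X^\varepsilon\le A\le X^{3/2},
\end{equation}
for a fixed smooth $w$ supported in $[1,2]$. We may assume $\varepsilon<1/2$.

Let $\rho>0$ be a small constant, and put $z=X^\rho$ and $D=\sqrt{2X}$. Call an integer \emph{rough} if it has no prime factor below $z$. Define
\[
\Theta(q)=\sum_{\substack{d\mid q,\ d\le D\\ d\text{ rough}}}\mu(d).
\]
For $X\le q\le2X$ we have
\begin{equation}\label{eq:identity}
\mathbf 1_{q\text{ prime}}=\mathbf 1_{q\text{ rough}}\,\Theta(q)-\mathbf 1_{q\text{ rough}}\,\mathbf 1_{P^+(q)\le D}\,\Theta(q),
\end{equation}
where $P^+(q)$ is the largest prime factor of $q$. Indeed, if $q=p\ell$ is rough and $p>D$, then $\ell<D$ and $\Theta(q)=\sum_{d\mid\ell}\mu(d)$. We estimate the contribution of each term of \eqref{eq:identity} to \eqref{eq:goal}.

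\emph{The first term.} We use the fundamental lemma of the sieve \cite[Lemma 6.3]{IK04} in dimension $2$. It provides weights $|\lambda_e^\pm|\le1$, supported on squarefree $e\le X^{\varepsilon/8}$ composed of primes below $z$, such that $1*\lambda^-\le\mathbf 1_{\text{rough}}\le1*\lambda^+$ and
\begin{equation}\label{eq:fundamental}
\sum_e(\lambda_e^+-\lambda_e^-)\prod_{p\mid e}\Big(\frac2p-\frac1{p^2}\Big)\ll\frac{\exp(-\varepsilon/(8\rho))}{(\log z)^2}.
\end{equation}
Replace $\mathbf 1_{\text{rough}}$ by $1*\lambda^+$. The product $de$ determines both $d$ and $e$, so Lemma \ref{lm:typeI} applies with $Q=DX^{\varepsilon/8}$. It gives a contribution $\lessapprox AX^{1-\varepsilon/8}$.

Put $E=1*(\lambda^+-\lambda^-)\ge0$. For each $a$, the replacement causes an error
\[
\ll\sum_{\substack{d\le D\\ d\text{ rough}}}\mu^2(d)\tau(d)\sum_{\ell\le2X/d}\tau(\ell)E(\ell).
\]
For $1\le U\le2X$,
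\[
\sum_{\ell\le U}\tau(\ell)E(\ell)\le2\sum_{g\le\sqrt U}\sum_{\substack{\ell\le U\\ g\mid\ell}}E(\ell)=2U\sum_{g\le\sqrt U}\sum_e\frac{\lambda_e^+-\lambda_e^-}{[g,e]}+O(U^{1/2}X^{\varepsilon/8}).
\]
The sum over $e$ is the mean value of $E(\ell)\mathbf 1_{g\mid\ell}$, so it is non-negative. We may thus extend the sum over $g$ to all $g$ with $P^+(g)\le X$. The double sum then equals $\prod_{p\le X}(1-1/p)^{-1}$ times the left side of \eqref{eq:fundamental}. Since $\sum_d\mu^2(d)\tau(d)/d\ll\rho^{-2}$, the first term of \eqref{eq:identity} contributes in total
\begin{equation}\label{eq:firstterm}
\ll\big(\rho^{-4}\exp(-\varepsilon/(8\rho))+o(1)\big)\frac{AX}{\log X}.
\end{equation}

\emph{The second term.} Here $q$ has $O_\rho(1)$ prime factors, so $\Theta(q)\kl(a,q)\ll_\rho1$. There are $O(X/z)$ non-squarefree values of $q$, and we ignore them. We write the sum over squarefree $q$ with $h$ prime factors as $1/h!$ times a sum over ordered tuples of distinct primes in $[z,D]$. We then divide these tuples into dyadic boxes $p_i\sim P_i$ with $P_1\cdots P_h\asymp X$. For $S\subseteq\{1,\dots,h\}$ put $P_S=\prod_{i\in S}P_i$.

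Let $\eta>0$ be another small constant. Call a box \emph{balanced} if some $P_S$ lies in $[X^{1/2-\eta},X^{1/2+\eta}]$. The corresponding $q$ are rough and have a divisor in $[X^{1/2-\eta},X^{1/2+2\eta}]$. By an upper bound sieve, the balanced boxes contribute
\begin{equation}\label{eq:balanced}
\ll_\rho\eta\,\frac{AX}{\log X}.
\end{equation}

On any other box $\Theta(q)$ is constant, because no divisor of $q$ is close to $D$. Relabel so that $P_1\ge\dots\ge P_h$. Since $P_1\le D$ and the box is not balanced, we have $P_1<X^{1/2-\eta}$, and so $h\ge3$. Choose $S$ maximal subject to
\[
1\in S\subseteq\{1,4,5,\dots,h\},\qquad P_S<X^{1/2-\eta}.
\]
We claim that $P_SP_3\ge X^{1/2-\eta}$. If $S$ omits some $i\ge4$, this follows from maximality and $P_3\ge P_i$. Otherwise $P_SP_3\asymp X/P_2>X^{1/2+\eta}$. As the box is not balanced, it follows that $P_SP_3>X^{1/2+\eta}$.

Let $S'$ be the complement of $S\cup\{3\}$. It contains $2$, so
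\[
P_3\le P_S,\ P_{S'}\ll X^{1/2-\eta}.
\]
Take $r=p_3$, and let $b,c$ be the products of the primes indexed by $S,S'$. Split their ranges into $O_\rho(1)$ dyadic intervals, and exchange $b$ and $c$ if necessary. Mellin inversion separates the variables in $w(rbc/X)$. When $a=mn$, the terms with $(rbc,m)>1$ contribute $O_\rho(X/z)$. For the other terms Theorem \ref{thm:trilinear} saves a power of $X$, provided that $M$ and $N$ exceed a fixed power of $X$.

There are only $(\log X)^{O_\rho(1)}$ boxes. Hence Lemma \ref{lm:factor} applies to the sum $T(a)$ over all boxes that are not balanced, with $T_0=X/\log X$. For fixed $\rho$ and $\eta$, these boxes contribute $o(AX/\log X)$.

We combine this with \eqref{eq:firstterm} and \eqref{eq:balanced}. Letting $X\to\infty$, then $\eta\to0$, and finally $\rho\to0$ proves \eqref{eq:goal}.
\end{proof}

\section{Comments and questions}

\subsection{Other exponential sums}
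In Proposition \ref{prop:trilinear}, Kloosterman sums enter only through Lemma \ref{lm:moment}. The proposition therefore holds for any uniformly bounded family of functions on the groups $\F_r^\times$ that satisfies the same moment bound, with alternate factors conjugated. Many trace functions with the required independence of dilates are described in \cite{FKM15}. The passage to primes also needs Lemma \ref{lm:typeI}. We know no analogue of that lemma for $\sym_k$ with $k\ge2$, and this is why Theorem \ref{thm:main} stops at the first moment.

\subsection{The size of the saving}
Theorem \ref{thm:trilinear} saves a power of $X$, whereas Theorem \ref{thm:main} gives no rate. The main losses come from two sets that we estimate trivially. One consists of the parameters $a$ without a suitable factorization, such as primes. The other consists of the moduli with a divisor close to $X^{1/2}$, where \eqref{eq:room} can fail. It would be interesting to treat either set with a power saving.

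\subsection{A fixed parameter}
The factor $m$ of $a$ makes the walk spread, and the factor $n$ supplies the final cancellation. For $a=1$ neither is present, and our method gives nothing. The estimate \eqref{eq:first} for a fixed $a$ remains open, as does the asymptotic formula for $\sum_{q\le X}|\kl(1,q)|$ proposed in \cite{Xi26}.

\end{document}
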